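\documentclass[12pt,a4paper,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sol}{\mathrm{Sol}}

\title{Heat kernels of half--spaces in hyperbolic spaces\\ and solvable Lie groups
\footnotetext{2020 MS Classification: Primary 58J35, 60J45; Secondary 22E30, 58J65.
{\it Key words and phrases}: hyperbolic spaces, horoballs, Dirichlet heat kernel,
Poisson kernel, solvable Lie groups.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor and for all times and points, the Dirichlet
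heat kernel of a horospherical half--space in any noncompact symmetric space of
rank one, and with it the joint density of the exit time and the exit place. For
times $t\ge1$ and distances $O(t)$ we obtain equally sharp estimates on all
homogeneous manifolds of negative curvature and on the group $\Sol$. For large $t$
the kernels of the half--space and of $\Sol$ contain a factor $\exp(-ct^{1/3})$.
We find the exact constant $c$ in arbitrary rank: for horoballs in all symmetric
spaces of noncompact type, and for the heat kernel of every connected linear Lie
group.
\end{abstract}

\section{Introduction}

Brownian motion stopped on a horosphere is a basic object of the potential theory
of the real hyperbolic space $\H^n$. For the half--space $D=\{x_n>a\}$ of the upper
half--space model, Byczkowski, Graczyk and St\'os \cite{BGS} expressed the Poisson
kernel through the zeros of a Macdonald function and proved that it decays like
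$|y|^{-2n+2}$. Further asymptotics and sharp two--sided estimates of this kernel
followed in \cite{BR}, \cite{BMR}, and the $\lambda$--Green functions of $D$ were
estimated in \cite{BBM}. All these objects are obtained, by integration in time,
from the Dirichlet heat kernel $p^D_t(x,y)$. For that kernel no estimate with the
same exponential factor on both sides seems to be known. Even for a Euclidean ball
such an estimate is fairly recent (\cite{MS}, see also \cite{S}).

Our first aim is a complete description of $p^D_t(x,y)$ up to a constant factor. It
shows an effect which the Poisson kernel does not detect. The heat kernel of $\H^n$
decays like $t^{-3/2}e^{-(n-1)^2t/4}$, whereas for fixed $x,y\in D$ and $t\ge1$
\begin{equation}\label{introH}
 p^D_t(x,y)\asymp t^{-5/6}\exp\Big(-\frac{(n-1)^2}{4}\,t
 -3\Big(\frac{\pi^2(n-1)^2}{4}\,t\Big)^{1/3}\Big).
\end{equation}

The exponent $1/3$ is familiar from analysis on Lie groups. By the work of
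Alexopoulos \cite{Al}, Hebisch \cite{Heb} and Varopoulos \cite{V}, the heat kernel
of a connected Lie group at the identity, divided by its exponential rate
$e^{-\lambda_0t}$, either decays polynomially or lies between
$\exp(-c_1t^{1/3})$ and $\exp(-c_2t^{1/3})$. The simplest group of the second kind
is $\Sol$, whose Brownian motion is studied in \cite{BSW}. The constants $c_1,c_2$
in these results do not match. Matching constants are known for lamplighter groups,
through the theorem of Donsker and Varadhan on the range of a random walk
(\cite{DV}, \cite{PS}), and Revelle \cite{Re} found precise asymptotics for the
lamplighter group over $\mathbb Z$. Our second aim is to close this gap for Lie
groups. We show that
\begin{equation}\label{introG}
 p^D_t(x,y)=\exp\big(-\lambda_0t-(c_*+o(1))\,t^{1/3}\big),\qquad
 c_*=\inf_m\big\{\lambda_1(P(m))+\Psi(m)\big\}.
\end{equation}
Here $D$ is a half--space in a simply connected solvable Lie group, or the whole of
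a connected linear Lie group, $\lambda_1(P(m))$ is the Dirichlet eigenvalue of a
Euclidean polyhedron, and $\Psi$ is a piecewise linear function read off from the
Lie algebra. Horoballs in symmetric spaces of any rank are a special case.

The Fourier transform used in \cite{BGS} leads to oscillatory integrals, which are
badly suited to lower bounds. We work with positive quantities only. As in
\cite{DHU}, we condition on the vertical component of the motion. In rank one the
horizontal component is then spread over a box whose size is set by the maximum of
the vertical path, and the task is to prove this with the loss of a constant factor
only. In higher rank the size of the box depends also on the commutators, and on
the order in which the path visits the faces of its range.

Section 2 contains the notation and some estimates for Brownian motion in an
interval. Section 3 is devoted to rank one. Its main result is Theorem \ref{main},
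which holds for all $t,x,y$ in symmetric and Damek--Ricci spaces. On a general
homogeneous manifold of negative curvature we prove it for $t\ge1$ and
$d(x,y)=O(t)$. In the same range Theorem \ref{sol} gives the heat kernel of $\Sol$.
In Section 4 we prove \eqref{introG} (Theorem \ref{rank}) and evaluate $c_*$ in
examples. In that generality we do not identify the terms of order lower than
$t^{1/3}$.

\section{Preliminaries}

Brownian motion always has the generator $\Delta$, not $\frac12\Delta$. The letters
$c,C$ stand for positive constants which depend only on the space and on parameters
fixed in the statement at hand. We write $f\lesssim g$ if $f\le Cg$, and
$f\asymp g$ if also $g\lesssim f$.

\medskip
{\bf Groups of rank one.}
Let $N$ be a simply connected nilpotent Lie group and let $G=N\rtimes\R$, of
dimension $n$, carry a left--invariant Riemannian metric. Let $T$ be a unit vector
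orthogonal to $\fn$ and $\Theta=\operatorname{ad}T|_{\fn}$. We assume that
$N=N_+\times N_-$, that $\Theta$ preserves $\fn_\pm$, and that its eigenvalues have
positive real parts on $\fn_+$ and negative real parts on $\fn_-$. Put
$Q_\pm=\pm\operatorname{tr}\Theta|_{\fn_\pm}$. Two cases will be considered.
\begin{itemize}
\item $G$ is a {\it Heintze group} if $N_-$ is trivial and $Q:=Q_+>0$. Every
homogeneous manifold of negative curvature is of this form \cite{Hei}.
\item $G$ is {\it of type $\Sol$} if $Q:=Q_+=Q_->0$.
\end{itemize}
We write points as $x=\eta_x\exp(z_xT)$ with $\eta_x\in N$. The half--space is
$D=\{z>0\}$. For the half--space $\{x_n>a\}$ of $\H^n$ we have $z_x=\log(x_n/a)$
and $Q=n-1$.

Let $X_i$ be an orthonormal basis of $\fn$ and $2\rho=Q_+-Q_-$. The volume element
is $e^{-2\rho z}d\eta\,dz$ and
$\Delta=\partial_z^2-2\rho\,\partial_z+\sum(e^{z\Theta}X_i)^2$. For a continuous
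function $\gamma$ on $[0,t]$, let $k_\gamma$ be the density at time $t$ of the
diffusion on $N$ which starts at the identity and has the generator
$\sum(e^{\gamma_s\Theta}X_i)^2$ at time $s$. Conditioning on the vertical component
and applying Girsanov's theorem we get
\begin{equation}\label{skew}
 p_t(x,y)\,dz_y=e^{-\rho^2t+\rho(z_x+z_y)}\,
 E^{z_x}\big[k_\gamma(\eta_x^{-1}\eta_y);\ \gamma_t\in dz_y\big],
\end{equation}
where $\gamma$ is a linear Brownian motion. For $p^D_t$ one adds the condition
$\min\gamma>0$.

For $\eta=(\eta_+,\eta_-)\in N$ put
\[
 h_+(\eta)=\inf\{z:|e^{-z\Theta}\log\eta_+|\le1\},\qquad
 h_-(\eta)=\sup\{z:|e^{-z\Theta}\log\eta_-|\le1\}.
\]
A Heintze group is Gromov hyperbolic, and its vertical lines are geodesics with a
common end. Thinness of ideal triangles gives the standard formula
\begin{equation}\label{dist}
 d(x,y)=2\max\{z_x,z_y,h_+(\eta_x^{-1}\eta_y)\}-z_x-z_y+O(1).
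\end{equation}

Among the Heintze groups are the Damek--Ricci spaces, in which we include all
noncompact symmetric spaces of rank one. They have nonpositive curvature, and in
the usual normalization the horospheres $\{z=\mathrm{const}\}$ have principal
curvatures in $[\frac12,1]$. Hence along a unit speed geodesic
\begin{equation}\label{concave}
 -(1-\dot z^2)\le\ddot z\le-\tfrac12(1-\dot z^2).
\end{equation}
Their heat kernel is a function of $r=d(x,y)$. By \cite{DM} and
\cite[Section 5]{ADY}, for all $t,r>0$
\begin{gather}
 p_t(r)\asymp H_t(r):=\frac{1+r}{t^{3/2}}\Big(1+\frac{1+r}{t}\Big)^{\frac{n-3}2}
 \exp\Big(-\frac{Q^2t}4-\frac{Qr}2-\frac{r^2}{4t}\Big),\label{ADY}\\
 -\partial_r\log p_t(r)\asymp r/t+r\wedge1.\label{grad}
\end{gather}

\medskip
{\bf Brownian motion in an interval.}
Consider an interval of length $L$. Let $f_r(t)$ be the density of leaving it at
time $t$ through a given endpoint, for the motion started at distance $r$ from that
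endpoint. Its Laplace transform at $\mu^2$ is $\sinh\mu(L-r)/\sinh\mu L$. The sharp
estimate of the heat kernel of an interval (\cite[Theorem 5.4]{PSZ}, \cite{MS})
gives
\begin{equation}\label{fr}
 f_r(t)\asymp\frac r{t^{3/2}}\,e^{-r^2/4t}\Big(1\wedge\frac{(L-r)L}t\Big)
 \Big(1+\frac t{L^2}\Big)^{5/2}e^{-\pi^2t/L^2}.
\end{equation}
Put $f_*=\lim_{r\to L}f_r/(L-r)$.

We use the classical decomposition of a path at its extrema (cf. \cite{CFS}). For
$0<x,y<L$,
\begin{equation}\label{J1}
 P^x(\min\gamma>0,\ \max\gamma\in dL,\ \gamma_t\in dy)
 =f_{L-x}*f_{L-y}(t)\,dL\,dy,
\end{equation}
and the joint density of $(\min\gamma,\max\gamma,\gamma_t)$ at $(0,L,y)$ is
\begin{equation}\label{J2}
 f_x*f_**f_{L-y}(t)+f_{L-x}*f_**f_y(t).
\end{equation}
Both formulas can be checked by differentiating the Green function of the interval
with respect to its endpoints. The factors of each convolution correspond to the
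pieces into which the extrema cut the path. Given their durations, the pieces are
independent Brownian bridges conditioned to stay in $[0,L]$.

\begin{lem}\label{conv}
Let $j\le3$, $F=f_{r_1}*\dots*f_{r_j}$ and $\ell=\sum r_i$. Then
\begin{align*}
 F(t)&\asymp\frac\ell{t^{3/2}}\,e^{-\ell^2/4t}
 \prod_i\Big(1\wedge\frac{(L-r_i)L}t\Big),&& t\le L^2,\\
 F(t)&\asymp\frac1t\,e^{-\pi^2t/L^2}
 \Big[\prod_i\Big(1+\frac{r_it}{L^3}\Big)-1\Big]\prod_i\Big(1-\frac{r_i}L\Big),
 && t\ge L^2.
\end{align*}
The two expressions are comparable when $t\asymp L^2$. For $t\le L^2$ the first is
at most $C(L^2/t)^{5}$ times the second.
\end{lem}
\begin{proof}
By scaling we take $L=1$. Let $t\le1$. The densities
$\varphi_r(s)=r(4\pi s^3)^{-1/2}e^{-r^2/4s}$ satisfy
$\varphi_r*\varphi_{r'}=\varphi_{r+r'}$. By \eqref{fr},
\[
 F(t)\asymp\varphi_\ell(t)\,E\prod_i\big(1\wedge(1-r_i)/s_i\big),
\]
where the $s_i$ are independent variables with densities $\varphi_{r_i}$,
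conditioned to have the sum $t$. The lower bound follows from $s_i\le t$. The
factors with $r_i\le\frac12$ are comparable to $1$. If $r_i>\frac12$, the factor is
at most $(t/s_i)(1\wedge(1-r_i)/t)$. Here $s_i$ is distributed as the time which a
three--dimensional Bessel bridge from $\ell\le3$ to $0$, of duration $t$, needs to
descend by $r_i$. Thus $P(s_i<\epsilon t)\le Ce^{-c/\epsilon}$, and H\"older's
inequality gives the upper bound.

Let $t\ge1$. By \eqref{fr}, the function $e^{\pi^2s}f_r(s)/(1-r)$ has mass
comparable to $1$ on $(0,\frac14)$ and is comparable to $r$ on $[\frac14,\infty)$.
Split every factor into these two parts. The term in which the second part is taken
exactly for $i\in I$ vanishes if $I$ is empty, and is comparable to
$t^{|I|-1}\prod_{i\in I}r_i$ otherwise. Summing over $I$ we get the second
estimate. The last two assertions are immediate.
\end{proof}

\begin{lem}\label{bridge}
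Fix $\epsilon>0$ and an integer $k\ge1$. Let $\gamma$ be a Brownian bridge of
duration $s$ conditioned to stay in $[0,L]$.

{\rm(a)} For arbitrary endpoints,
$E\big(\int_0^se^{-\epsilon\gamma_v}dv\big)^k\lesssim(1+s/L^3)^k$.

{\rm(b)} If $\gamma$ goes from $0$ to $r$, and $\theta$ is the minimum of $1$,
$s/2$ and the hitting time of $2$, then $E\theta^{-k}\lesssim(1+(1+r)/s)^k$.
\end{lem}
\begin{proof}
(a) By the Markov property it suffices to take $k=1$. The bridge is stochastically
increasing in its endpoints, so we may assume that both are $0$. The density of
$\gamma_v$ at $z$ is then $f_z(v)f_z(s-v)/g(s)$, where
\[
 g(s)=\lim_{r\to0}f_r(s)/r\asymp(s^{-3/2}+L^{-3})e^{-\pi^2s/L^2}.
\]
By \eqref{fr}, $f_z(v)\lesssim ze^{-z^2/4v}g(v)$. So for $v\le s/2$ the density is
at most $Cz^2e^{-z^2/4v}(v^{-3/2}+L^{-3})$. The integral of this in $v$ is at most
$C(z+z^2s/L^3)$, and we conclude by symmetry.

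(b) The path is stochastically smaller than a three--dimensional Bessel bridge from
$0$ to $r$. The latter is at most $rv/s$ plus the modulus of a three--dimensional
Brownian bridge from $0$ to $0$.
\end{proof}

Given $t\ge1$ and $u\ge1$, we use throughout Section 3 the notation
\begin{equation}\label{mw}
\begin{gathered}
 \psi(L)=QL+\frac{\pi^2t}{L^2},\qquad L_t=\Big(\frac{2\pi^2t}Q\Big)^{1/3},\\
 m=\max(u,L_t),\qquad w=\frac m{m-L_t+\sqrt m}.
\end{gathered}
\end{equation}
Thus $m$ minimizes $\psi$ on $[u,\infty)$, and $\frac12\le w\le\sqrt m$. The next
lemma says that $w$ is the width of this minimum.

\begin{lem}\label{laplace}
For every fixed $b>0$ we have $\psi(m+bw)-\psi(m)\asymp1$. For fixed $p\ge Q+1$ and
$k\ge0$,
\[
 \int_0^\infty\Big(1+\frac{|L-m|}w+\frac mL\Big)^k
 e^{-\psi(L)-p(u-L)_+}\,dL\lesssim we^{-\psi(m)}.
\]
\end{lem}
\begin{proof}
For $L\ge L_t$ we have $\psi'(L)=Q(1-L_t^3/L^3)\asymp(L-L_t)/L$. Hence
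$\psi(m+bw)-\psi(m)\asymp w(m-L_t+w)/m\asymp1$. We claim that
\[
 \psi(L)+p(u-L)_+-\psi(m)\ge c|L-m|/w-C.
\]
For $L>m$ this follows by convexity. For $L<m=u$ the left side has slope at most
$-1$. For $L<m=L_t$ we use $\psi'(m)=0$, $\psi''\ge c/m$ and $w=\sqrt m$. It
remains to absorb $m/L$ when $L\le m/2$. There $m\le4|L-m|^2/w^2$, and for $L<1$
the powers of $1/L$ are absorbed by $\exp(-\pi^2t(L^{-2}-1))$.
\end{proof}

\section{Heat kernel of half--space}

We begin with two lemmas. The first one describes the horizontal motion when the
vertical path is given. Fix $\epsilon>0$ such that $e^{-v\Theta}|_{\fn_+}$ and
$e^{v\Theta}|_{\fn_-}$ have norms $O(e^{-\epsilon v})$ for $v\ge0$.

\begin{lem}\label{evol}
Let $\gamma$ be continuous on $[0,t]$, with maximum $M$ and minimum $M'$, and put
\[
 S=\int_0^t\big(e^{-\epsilon(M-\gamma_s)}+e^{-\epsilon(\gamma_s-M')}\big)ds.
\]
Suppose that $[0,t]$ contains two disjoint intervals of length $\theta\le1$, with
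$\gamma\ge M-2$ on the first and $\gamma\le M'+2$ on the second. Then for every $p$
there is $C$ such that
\[
 k_\gamma(\eta)\le C(S+\theta^{-1})^C\,e^{-Q_+M+Q_-M'}\,
 e^{-p(h_+(\eta)-M)_+-p(M'-h_-(\eta))_+}.
\]
If $S+\theta^{-1}\le A$, $h_+(\eta)\le M$ and $h_-(\eta)\ge M'$, then
$k_\gamma(\eta)\ge c(A)\,e^{-Q_+M+Q_-M'}$.

For a Heintze group the same holds with all terms and conditions involving $M'$
omitted.
\end{lem}
\begin{proof}
Apply the automorphism of $N$ equal to $e^{-M\Theta}$ on $\fn_+$ and to
$e^{-M'\Theta}$ on $\fn_-$. Its Jacobian is $e^{-Q_+M+Q_-M'}$. Let $\eta'$ be the
image of $\eta$, and write $\langle\eta\rangle=1+|\log\eta|$. Then
$\langle\eta'_+\rangle\ge ce^{\epsilon(h_+(\eta)-M)_+}$, and $\eta'_+$ is bounded
when $h_+(\eta)\le M$. The same applies to $\eta'_-$.

The new generator is $\sum X_i(s)^2$ with $\int\sum|X_i(s)|^2ds\lesssim S$. The
exponential coordinates of an increment of this diffusion are finite sums of
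iterated stochastic integrals. Each of their moments is therefore bounded by a
power of $1+S$, up to a constant.

The increment over the first interval is the image of a variable $(\xi_+,\xi_-)$
under an automorphism which is the identity on $N_+$ and has bounded norm on
$\fn_-$. Here $(\xi_+,\xi_-)$ is the position at time $\theta$ of a diffusion with
a uniformly elliptic left--invariant generator in divergence form. By the
Aronson--Moser estimates its density is at most
$C\theta^{-C}\Phi_+(\xi_+)\Phi_-(\xi_-)$, where $\Phi_\pm$ are fixed probability
densities which decay faster than any power of $\langle\cdot\rangle$. On any fixed
ball it is bounded below by a positive constant if $\theta\ge1/A$. The second
interval gives in the same way a variable $(\xi'_+,\xi'_-)$, with the roles of
$N_+$ and $N_-$ exchanged.

For the upper bound replace the two densities by their majorants, and condition on
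all the variables except $\xi_+$ and $\xi'_-$. The endpoint of the diffusion is
$(v_1\xi_+v_2,\,v_3\xi'_-v_4)$, where the moments of $\langle v_i\rangle$ are
bounded by powers of $1+S$. Its conditional density at $\eta'$ is
\[
 \Phi_+(v_1^{-1}\eta'_+v_2^{-1})\,\Phi_-(v_3^{-1}\eta'_-v_4^{-1}).
\]
Multiplication in $N$ is polynomial. So for every $k$ this is at most
$C\prod\langle v_i\rangle^C(\langle\eta'_+\rangle\langle\eta'_-\rangle)^{-k}$, and
we take the expectation.

For the lower bound note that, with probability at least $\frac12$, the increments
over the three remaining intervals lie in a ball depending only on $A$. Restrict
$\xi_-$ and $\xi'_+$ to the unit ball. The values of $\xi_+$ and $\xi'_-$ which
lead to $\eta'$ then lie in a ball depending only on $A$, where both densities are
bounded below.
\end{proof}

The second lemma is needed for short times and for very large distances.

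\begin{lem}\label{oneside}
Let $G$ be a Damek--Ricci space, $x,y\in D$ and $d=d(x,y)$.

{\rm(a)} For all $t>0$,
$\ p^D_t(x,y)/p_t(x,y)\lesssim z_x(\sqrt t+t+z_y+d\wedge d^2)/t$.

{\rm(b)} There is $C_1$ with the following property. Fix $c_0>0$. If
$z_y\ge c_0\sqrt t$, and either $t\le1$ or $z_y\ge C_1t$, then
$p^D_t(x,y)/p_t(x,y)\gtrsim1\wedge z_xz_y/t$.
\end{lem}
\begin{proof}
The quotient is the probability that the bridge from $x$ to $y$ stays in $D$. Put
$r=d(\cdot,y)$. By \eqref{grad}, the generator of the bridge at time $s$ is
$\Delta-\kappa\partial_r$ with $\kappa\asymp r/(t-s)+r\wedge1$. So its height $z$
is a Brownian motion with the drift $-Q+\kappa\sigma$, where
$\sigma=-\partial_rz\le1$. By \eqref{concave},
\begin{equation}\label{slope}
 z_y-z\le\sigma r\le z_y-z+r^2/2.
\end{equation}

(a) Put $h=t/(\sqrt t+t+z_y+d\wedge d^2)$, so that $h\le1\wedge\sqrt t$. We may
assume $z_x<h$. In the region $\{0<z<h,\ r<d+\sqrt t,\ s<h^2/2\}$ the drift of $z$
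is at most $C/h$, by \eqref{slope}. Since $\Delta r\lesssim1+1/r$, the generator
applied to $(r-d)_+^2/t$ is at most $C/h^2$ there. Hence, for $A$ large and then
$b>0$ small, the function
\[
 1-e^{-Az/h}+b\big(s/h^2+(r-d)_+^2/t\big)
\]
is a nonnegative supermartingale until the bridge leaves the region. It starts
below $Az_x/h$, and it is at least $c$ if the exit occurs with $z>0$. This proves
(a).

(b) By \eqref{slope}, on $\{z\le z_y/2\}$ the drift is at least $\mu=c_1z_y/t-Q$.
Thus $z$ dominates a Brownian motion with the drift $\mu$, started at
$z_x\wedge z_y/2$ and reflected downwards at $z_y/2$. Take $C_1=2Q/c_1$. Then
either $\mu\asymp z_y/t$, or $z_y\lesssim t\le1$ and $|\mu|z_y\lesssim1$. In both
cases the reflected motion reaches $z_y/2$ before $0$ with probability at least
$c(1\wedge z_xz_y/t)$. As $t\lesssim z_y^2$, it then avoids $0$ for a further time
$t$ with probability at least $c$.
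\end{proof}

We can now prove the main result of this section. For $x,y\in D$ put $d=d(x,y)$ and
\[
 u=1+\tfrac12(d+z_x+z_y),\qquad\omega=\sqrt t+z_x+z_y+d\wedge d^2.
\]
Up to a bounded error, $u$ is the greatest height of a geodesic from $x$ to $y$.

\begin{thm}\label{main}
Let $G$ be a Damek--Ricci space, for instance $\H^n$. For all $x,y\in D$ and
$0<t\le u^2$,
\begin{equation}\label{main1}
 p^D_t(x,y)\asymp H_t(d)\Big(1\wedge\frac{z_x\omega}t\Big)
 \Big(1\wedge\frac{z_y\omega}t\Big).
\end{equation}
For $t\ge u^2$, with $m,w$ as in \eqref{mw} and $r_x=m-z_x+w$, $r_y=m-z_y+w$,
\begin{equation}\label{main2}
\begin{split}
 p^D_t(x,y)\asymp{}&\frac{z_xz_y\,w}{m^5}\Big(r_x+r_y+\frac{r_xr_y\,t}{m^3}\Big)\\
 &\times\exp\Big(-\frac{Q^2t}4+\frac Q2(z_x+z_y)-Qm-\frac{\pi^2t}{m^2}\Big).
\end{split}
\end{equation}
On an arbitrary Heintze group with an arbitrary left--invariant metric, and for any
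fixed $K$, the same estimates hold in the range $t\ge1$, $d\le Kt$.
\end{thm}
\begin{proof}
{\it Case $t\ge1$, $d\le Kt$.} Here $G$ is any Heintze group. Let $I$ denote
$p_t^D(x,y)$ divided by $\exp(-Q^2t/4+Q(z_x+z_y)/2)$. For $L>\max(z_x,z_y)$ put
\[
 J(L)=f_{L-z_x}*f_{L-z_y}(t),\qquad\ell=2L-z_x-z_y.
\]
In \eqref{skew} we condition on $\max\gamma=L$, using \eqref{J1}. One of the two
pieces of the path lasts at least $t/2$. Apply Lemma \ref{bridge} to $L-\gamma$,
part (a) to both pieces and part (b) to the longer one. The $k$-th conditional
moment of $S+\theta^{-1}$ is then at most $C(1+t/L^3+\ell/t)^k$. By Lemma
\ref{evol} and \eqref{dist}, for every $p$,
\begin{equation}\label{up}
 I\lesssim\int(1+t/L^3+\ell/t)^C\,e^{-QL-p(u-L)_+}J(L)\,dL.
\end{equation}
By Markov's inequality and the second part of that lemma,
\begin{equation}\label{low}
 I\gtrsim\int_Ue^{-QL}J(L)\,dL
\end{equation}
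for any set $U$ on which $t/L^3$ and $\ell/t$ are bounded and $L\ge u+C_0$. The
constant $C_0>0$ comes from \eqref{dist}.

Let $t\le u^2$. We claim that $I\asymp e^{-Qu}J(u)$. At $L=u$ we have
$\ell=d+2\lesssim t$. The lower bound follows from \eqref{low} with
$U=[u+C_0,u+C_0+1]$ and from Lemma \ref{conv}. For $L\ge u/2$ the same lemma gives
\[
 J(L)\lesssim J(u)\,(1+|L-u|)^3e^{(K+2)(u-L)_+}.
\]
So for large $p$ this part of \eqref{up} is at most $Ce^{-Qu}J(u)$. For $L\le u/2$
the lemma gives $(1+t/L^3+\ell/t)^CJ(L)\lesssim z_xz_yu^{C'}$. On the other hand
$e^{-Qu}J(u)\gtrsim z_xz_ye^{-C''u}$ with $C''$ independent of $p$. The factor
$e^{-pu/2}$ therefore disposes of this part, and the claim is proved. Since now
$\omega\asymp u$, Lemma \ref{conv} turns the claim into \eqref{main1}.

Let $t\ge u^2$, so that $m^2\lesssim t\lesssim m^3$. By Lemma \ref{conv},
\[
 e^{-QL}J(L)\asymp\frac{z_xz_y}{L^5}
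 \Big(\ell+\frac{(L-z_x)(L-z_y)\,t}{L^3}\Big)e^{-\psi(L)}
\]
for $L\lesssim\sqrt t$. For larger $L$ the upper bound persists with an extra
factor $(L/m)^{10}$. Take $U=[m+2C_0w,\,m+(2C_0+1)w]$ in \eqref{low}. On $U$ we
have $L\asymp m$, $L-z_x\asymp r_x$, $L-z_y\asymp r_y$ and, by Lemma \ref{laplace},
$\psi(L)=\psi(m)+O(1)$. This gives the lower bound in \eqref{main2}. For general
$L$, the non--exponential factors in \eqref{up} exceed their values on $U$ by at
most a power of $1+|L-m|/w+m/L$, up to a constant. Lemma \ref{laplace} gives the
upper bound.

\smallskip
{\it Case $t\le1$ or $d\ge Kt$.} Here $G$ is a Damek--Ricci space and $K$ is a
large constant. We have $t\le u^2$ and $t\lesssim\omega$. As in \cite{MS} and
\cite{S}, we cut the bridge at the time $t/2$. If $W$ is its position at that time,
then
\begin{equation}\label{CK}
 \frac{p^D_t}{p_t}(x,y)=E\Big[\frac{p^D_{t/2}}{p_{t/2}}(x,W)\,
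 \frac{p^D_{t/2}}{p_{t/2}}(y,W)\Big].
\end{equation}
Let $o$ be the midpoint of the segment $[x,y]$ and $R=d(W,o)$. From \eqref{concave}
we get
\[
 z_o\asymp z_x+z_y+d\wedge d^2.
\]
For the lower bound note that, in one of the two directions from $o$, the slope of
$z$ at distance $s$ is at most $-\tanh(s/2)$.

Nonpositive curvature gives $d(x,W)^2+d(y,W)^2\ge d^2/2+2R^2$. By \eqref{ADY}, the
density of $W$ is at most $Ct^{-n/2}(2+d+R)^Ce^{-R^2/t}$. The sphere of radius $R$
has area at most $CR^{n-1}e^{QR}$. Therefore
\[
 ER^2\lesssim t\log(2+d)+t^2\lesssim\omega^2.
\]
By Lemma \ref{oneside}(a), the first quotient under the expectation in \eqref{CK}
is at most $C(1\wedge z_x\omega/t)(1+R/\omega)$, and similarly for the second. This
proves the upper bound in \eqref{main1}.

For the lower bound suppose first that $z_o^2\ge A(t\log(2+d)+t^2)$ with a large
constant $A$. Then $z_W\ge z_o/2\gtrsim\omega$ with probability at least $\frac12$,
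and Lemma \ref{oneside}(b) applies to both quotients. If $K$ is large, this covers
all $t\ge1$. In the remaining case $t\le1$, $d\lesssim1$ and $\omega\asymp\sqrt t$.
Consider the ball of radius $\sqrt t$ whose centre lies $2\sqrt t$ above $o$. On it
$d(x,\cdot)^2+d(y,\cdot)^2\le d^2/2+Ct$, because this function has a critical point
at $o$ and a bounded Hessian. By \eqref{ADY}, $W$ lies in the ball with probability
at least $c$. There $z_W\ge\sqrt t$, and Lemma \ref{oneside}(b) applies again.
\end{proof}

\begin{cor}[Poisson kernel in space and time]\label{poisson}
Let $P_t(x,y)$, $y\in\partial D$, be the joint density of the time and the place at
which Brownian motion started at $x$ leaves $D$. In the ranges of Theorem
\ref{main},
\[
 P_t(x,y)\asymp H_t(d)\,\frac\omega t\Big(1\wedge\frac{z_x\omega}t\Big),
 \qquad t\le u^2.
\]
For $t\ge u^2$, $P_t(x,y)$ is comparable to the right side of \eqref{main2} with
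the leading factor $z_y$ removed and $z_y=0$ elsewhere.
\end{cor}
\begin{proof}
The density is the normal derivative $\lim_{z_y\to0}p^D_t(x,y)/z_y$.
\end{proof}

For fixed $x$ and distant $y$, integration in $t$ gives a Poisson kernel comparable
to $e^{-Qd}$. In $\H^n$ this is the decay $|y|^{-2n+2}$ of \cite{BGS}. The integral
is dominated by $t\asymp d$, which is why the second regime does not show there.

\begin{cor}\label{free}
On every Heintze group, and so on every homogeneous manifold of negative curvature,
$p_t(x,y)\asymp H_t(d)$ for $t\ge1$ and $d\le Kt$.
\end{cor}
\begin{proof}
Translate $x$ and $y$ by $\exp(vT)$ and let $v\to\infty$ in \eqref{main1}.
\end{proof}

\medskip
{\bf Groups of type $\Sol$.}
On these groups the factor $N_-$ confines the vertical motion from below, as the
boundary of $D$ did. For $y=\eta\exp(zT)$ put
\begin{gather*}
 a_+=\big(h_+(\eta)-\max(0,z)\big)_+,\qquad a_-=\big(\min(0,z)-h_-(\eta)\big)_+,\\
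 u=2+a_++a_-+|z|.
\end{gather*}
The number $u$ is comparable to $1+d(e,y)$.

\begin{thm}\label{sol}
Let $G$ be of type $\Sol$, with any left--invariant metric, and fix $K$. Let
$t\ge1$ and $u\le Kt$. If $t\le u^2$, then
\[
 p_t(e,y)\asymp\frac{u^2}{t^{5/2}}\,\exp\Big(-Qu-\frac{(2u-|z|)^2}{4t}\Big)
 \prod_\pm\Big(1\wedge\frac{(1+a_\pm+|z|)u}t\Big).
\]
If $t\ge u^2$, then, with $m,w$ as in \eqref{mw} and $s=m-u+w$,
\[
 p_t(e,y)\asymp\frac{ws}{m^5}\,\exp\Big(-Qm-\frac{\pi^2t}{m^2}\Big)
 \prod_\pm(a_\pm+s+|z|)\Big(1+\frac{(a_\pm+s)\,t}{m^3}\Big).
\]
\end{thm}
\begin{proof}
In \eqref{skew} we condition on $\max\gamma=\max(0,z)+A_+$ and
$\min\gamma=\min(0,z)-A_-$. Put $L=A_++A_-+|z|$ and let $J$ be the density
\eqref{J2}. By Lemma \ref{conv}, its dominant term is $f_{A_+}*f_**f_{A_-}$, and
\begin{align}
 J&\asymp\frac{L^2}{t^{5/2}}\,e^{-(2L-|z|)^2/4t}
 \prod_\pm\Big(1\wedge\frac{(A_\pm+|z|)L}t\Big),&&t\le L^2,\label{Ja}\\
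 J&\asymp\frac1{L^5}\,e^{-\pi^2t/L^2}
 \prod_\pm(A_\pm+|z|)\Big(1+\frac{A_\pm t}{L^3}\Big),&&t\ge L^2.\label{Jb}
\end{align}

The moments of $S$ are bounded by Lemma \ref{bridge}(a). If $L<2$ we can take
$\theta=\frac12$. If $L\ge2$, we place the two intervals of Lemma \ref{evol} at the
two ends of the middle piece of the path. When this piece lasts a time $v$, Lemma
\ref{bridge}(b) gives $E\theta^{-k}\lesssim(1+L/v)^k$. By \eqref{fr},
$(1+L/v)^kf_*(v)\lesssim f_{L-1}(v)$. So $J$ times the $k$-th conditional moment of
$S+\theta^{-1}$ is at most $C(1+t/L^3)^kJ'$, where $J'$ is \eqref{J2} with
$f_{L-1}$ in place of $f_*$ (and $J'=J$ if $L<2$). By Lemma \ref{conv}, $J'$
satisfies the upper bounds \eqref{Ja} and \eqref{Jb}, with $2L-|z|-1$ in place of
$2L-|z|$. In particular $J'\lesssim J$ when $L\lesssim t$.

Write $A_\pm=a_\pm+1+e_\pm$, so that $L=u+e_++e_-$. Lemma \ref{evol} now gives
\[
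 p_t(e,y)\lesssim\iint(1+t/L^3)^C\,e^{-QL-p(-e_+)_+-p(-e_-)_+}\,J'\,de_+de_-.
\]
It also gives $p_t(e,y)\gtrsim\iint_Ue^{-QL}J\,de_+de_-$ for any
$U\subset\{e_\pm\ge0\}$ on which $t/L^3$ and $L/t$ are bounded.

Let $t\le u^2$. The lower bound comes from $U=[0,1]^2$. For $L\ge u/2$, the bound
for $J'$ exceeds its value at $e_\pm=0$ by at most the factor
$C(1+|e_+|+|e_-|)^{C}e^{3K(u-L)_+}$, which is integrable against the weight when
$p$ is large. The part $L\le u/2$ contributes at most $Cu^Ce^{-pu/2}$, and this is
negligible as in Theorem \ref{main}.

Let $t\ge u^2$. Take $U=\{m+w\le L\le m+2w,\ e_\pm\ge(L-u)/3\}$. This set has area
comparable to $ws$, and on it $A_\pm\asymp a_\pm+s$. The lower bound follows. For
the upper bound integrate first along the line $e_++e_-=L-u$. This produces a
factor $C(1+|L-u|)e^{-p(u-L)_+/2}$, and in the polynomial factors it replaces
$e_\pm$ by $|L-u|$. Since $1+|L-u|\lesssim s(1+|L-m|/w)$, Lemma \ref{laplace}
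completes the proof.
\end{proof}

{\bf Examples.}
For fixed $x,y\in D$ and $t\to\infty$ we have $m=L_t$, $w\asymp t^{1/6}$ and
$r_x\asymp r_y\asymp t^{1/3}$. Thus in $\H^n$ the estimate \eqref{main2} becomes
\eqref{introH}. For $\Sol$ with the metric $e^{-2z}dx_1^2+e^{2z}dx_2^2+dz^2$ we
have $Q=1$, $h_+=\log|x_1|$ and $h_-=-\log|x_2|$. In particular
\[
 p_t(e,e)\asymp t^{1/6}\exp\big(-3(\pi^2t/4)^{1/3}\big),\qquad t\ge1.
\]
The power $1/6$ is the one found by Revelle \cite{Re} on the lamplighter group.

\section{Asymptotic behavior in arbitrary rank}

From now on $G$ is any simply connected solvable Lie group. It acts freely,
properly and isometrically on a connected Riemannian manifold $X$, with a compact
quotient $Z$. The main example is $X=G$ with a left--invariant metric. Put
$N=[G,G]$ and $\fa=\mathfrak g/\fn$, and let $a:G\to\fa$ be the quotient
homomorphism. Fix a Cartan subalgebra $\fc$ of $\mathfrak g$. Grouping its
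generalized eigenspaces according to the real parts of the eigenvalues, we get
\[
 \fn=\bigoplus_{\alpha\in\Sigma}\fn_\alpha,\qquad\Sigma\subset\fa^*,\qquad
 [\fn_\alpha,\fn_\beta]\subset\fn_{\alpha+\beta}.
\]
The root $0$ may occur. Put $2\rho=\sum(\dim\fn_\alpha)\alpha$. Let
$\sigma:\fa\to G$ be a linear section of $\fc\to\fa$ followed by $\exp$. Each
$g\in G$ is uniquely of the form $\eta\,\sigma(a)$ with $\eta\in N$, and
$e^{-2\rho(a)}d\eta\,da$ is a left Haar measure.

\medskip
{\bf The centred diffusion.}
There is a positive function $\phi$ on $X$ with
$\phi(gx)=e^{\rho(a(g))}\phi(x)$ and $\Delta\phi=-\lambda_0\phi$. It is given by
the principal eigenfunction of an elliptic operator on $Z$. Let $Y_t$ be the
diffusion generated by the $G$--invariant operator
$\phi^{-1}(\Delta+\lambda_0)\phi$. Its kernel with respect to
$\phi^2d\mathrm{vol}$ is
\[
 \tilde p_t(x,y)=e^{\lambda_0t}p_t(x,y)/\phi(x)\phi(y).
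\]
Since $G$ is contractible, $X=G\times Z$, and $\phi^2d\mathrm{vol}$ is a multiple
of $d\eta\,da\,d\beta$ for a probability measure $\beta$ on $Z$.

Thus $N\backslash X$ is a weighted manifold on which $\fa$ acts cocompactly,
preserving both the metric and the measure. Hodge theory on its quotient by a
lattice gives a harmonic equivariant map $a:X\to\fa$. We choose the trivialization
so that $a(g,\zeta)=a(g)$, and we make $\fa$ Euclidean by setting
$|\xi|^2=\int_Z|\nabla(\xi\circ a)|^2d\beta$ for $\xi\in\fa^*$. By the central
limit theorem for martingales, $L^{-1}(a(Y_{L^2t})-a(Y_0))$ converges to Brownian
motion in $\fa$, uniformly in the starting point. For $X=G$ all this is explicit:
$\phi=e^{\rho\circ a}$, $\lambda_0=|\rho|^2$, the metric of $\fa$ is the quotient
metric, and $a(Y_t)$ is a Brownian motion.

Let $\lambda_1(P)$ be the bottom of the Dirichlet spectrum of an open convex set
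$P\subset\fa$, with $\lambda_1(\emptyset)=\infty$. Apply the limit theorem on
consecutive time intervals whose length is a large multiple of $L^2$. This gives
the standard small deviation bounds (cf. \cite{Mo}): if
$\lambda<\lambda_1(P)<\lambda'$ and $L$ is large, then for all $j$
\begin{align}
 P^x\big(a(Y_i)\in LP\text{ for }i=0,1,\dots,j\big)&\le Ce^{-\lambda j/L^2},
 \label{sd1}\\
 P^x\big(a(Y_s)\in LP\text{ for }0\le s\le j\big)&\ge ce^{-\lambda'j/L^2}.
 \label{sd2}
\end{align}
The first bound is uniform in $x$. The second is uniform for $a(x)/L$ in a compact
subset of $P$.

\medskip
{\bf The constant.}
We consider $D=a^{-1}(\Omega)$ in two cases. Either $\Omega=\fa$, so that $D=X$, or
$X=G$ and $\Omega=\{\xi>0\}$ for some nonzero $\xi\in\fa^*$.

In this section $m$ denotes a vector $(m_\alpha)_{\alpha\in\Sigma}$ of real
numbers, with $m_0=0$ if $0\in\Sigma$. Choose a basis $X_1,\dots,X_q$ of $\fn$ made
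of root vectors. We call them {\it letters}, and give a letter from $\fn_\alpha$
the weight $m_\alpha$. A {\it monomial} is a letter or an iterated bracket of
letters, and its weight is the sum of the weights of its letters. Let $\fn(s)$ be
the span of the monomials of weight at least $s$. Define
\begin{gather*}
 \Psi(m)=\int_0^\infty\dim\fn(s)\,ds,\qquad
 P(m)=\{a\in\Omega:\ \alpha(a)<m_\alpha\text{ for }\alpha\in\Sigma\setminus\{0\}\},\\
 c_*=\inf_m\big\{\lambda_1(P(m))+\Psi(m)\big\}.
\end{gather*}
The function $\Psi$ is increasing, Lipschitz and homogeneous of degree one. If $N$
is abelian, then $\Psi(m)=\sum(\dim\fn_\alpha)(m_\alpha)_+$.

\medskip
{\bf Boxes in $N$.}
Let $L\ge1$. Choose a basis $V_1,\dots,V_q$ of $\fn$ made of monomials, with
weights $s_1,\dots,s_q$, such that $\fn(s)$ is spanned by the $V_i$ with
$s_i\ge s$. Then $\Psi(m)=\sum(s_i)_+$. Let $\|\cdot\|_m$ be the Euclidean norm for
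which the vectors $e^{Ls_i}V_i$ are orthonormal, and put
$B_m(R)=\exp\{V:\|V\|_m\le R\}$. For $m=0$ this is an ordinary ball.

We have $[\fn(s),\fn(s')]\subset\fn(s+s')$, and there are only finitely many
monomial bases. So the structure constants in the basis $e^{Ls_i}V_i$ are bounded
uniformly in $L$ and $m$. The same is true of the norms of the rescaled letters
$\tilde X_j=e^{Lm_\alpha}X_j$, where $X_j\in\fn_\alpha$. By the
Campbell--Hausdorff formula, for $R\ge2$
\begin{equation}\label{prod}
 \text{a product of $j$ elements of $B_m(R)$ lies in $B_m((jR)^C)$.}
\end{equation}
In the next three lemmas $R\ge2$, $|\cdot|$ applied to a set is its Haar measure,
and the constants do not depend on $L$, $m$ or $R$.

\begin{lem}\label{boxes}
We have $|B_0(R)B_m(R)|\le R^Ce^{L\Psi(m)}$, and for all $\eta,\eta'\in N$
\[
 |B_m(R)\cap\eta B_0(R)\eta'|\le R^Ce^{-L\Psi(m)}|B_m(1)|.
\]
\end{lem}
\begin{proof}
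Haar measure is Lebesgue measure in exponential coordinates. Hence
$|B_m(1)|\asymp e^{L\sum s_i}$ and
$|B_0(1)\cap B_m(1)|\asymp e^{-L\Psi(m)}|B_m(1)|$. The convolution of the
indicators of $B_0(R)B_0(1)$ and $B_m(1)B_m(R)$ is at least $|B_0(1)\cap B_m(1)|$
on $B_0(R)B_m(R)$. Together with \eqref{prod} this gives the first bound.

A left translate of the set in the second bound is contained in the intersection of
$B_m(R^C)$ and $\eta'^{-1}B_0(R^C)\eta'$. Two filtrations of a vector space have a
common adapted basis. Take such a basis for the filtration $\fn(s)$ and the lower
central series. In it $\Ad\eta'$ is triangular and unipotent. So, when the earlier
coordinates are fixed, the coordinate of weight $s_i$ ranges over an interval of
length at most $R^C\min(1,e^{Ls_i})$. Fubini's theorem finishes the proof.
\end{proof}

The next lemma is the key to the upper bound. It shows that a bounded number of
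random steps fills the box, whatever happens inside the box between these steps.
The passage through $L^{1+\nu}$ goes back to Ricci and Stein \cite{RS}. Extend the
sequence $\tilde X_j$ periodically, with period $q$.

\begin{lem}\label{mix}
There is an integer $K\ge2$, depending only on $G$, with the following property.
Let $v_0,\dots,v_K\in B_m(R)$, and let $\tau_j$ be independent and uniform on
$[0,l_j]$, where $R^{-1}\le l_j\le R$. Then
\[
 v_0\exp(\tau_1\tilde X_1)\,v_1\cdots\exp(\tau_K\tilde X_K)\,v_K
\]
has a density bounded by $R^C/|B_m(1)|$.
\end{lem}
\begin{proof}
Identify $\fn$ with $\R^q$ by means of the basis $e^{Ls_i}V_i$. Consider all
nilpotent brackets on $\R^q$, together with vectors $\tilde X_1,\dots,\tilde X_q$,
which obey the uniform bounds stated before \eqref{prod} and for which some $q$
monomials in the $\tilde X_j$ form the standard basis. These data form a compact
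semialgebraic set, and ours belong to it for all $L$ and $m$.

Take any data from this set and any $v_j$. The product of the first $q^2$ steps is
a polynomial map of $\tau\in\R^{q^2}$, of bounded degree. We claim that its rank is
$q$ somewhere. Moving the $v_j$ to the right replaces the $\tilde X_j$ by
conjugates. Any $q$ consecutive conjugates still generate the Lie algebra, since
they are unchanged modulo the commutator. The Zariski closures of the successive
products of the corresponding one--parameter groups are irreducible and increasing.
If the dimension does not grow during $q$ consecutive steps, then the closure is
invariant under a generating family of subgroups, so it is the whole group. This
proves the claim.

Consider the largest modulus of a coefficient of a $q\times q$ Jacobian minor of
this map. Its minimum over all data and all $v_j$ in the ball of radius $R$ is a
positive semialgebraic function of $R$, so it is at least $R^{-C}$. Hence for one
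of the minors $\mathcal J$, and for a small $\nu>0$ depending only on the degree,
$E|\mathcal J(\tau)|^{-\nu}\le R^C$. Fix the $q^2-q$ variables which are not
differentiated in $\mathcal J$. By B\'ezout's theorem a point has boundedly many
nondegenerate preimages. The change of variables formula, followed by Jensen's
inequality in the fixed variables, shows that the product has a density $f$ with
\[
 \int f^{1+\nu}\le R^CE|\mathcal J(\tau)|^{-\nu}\le R^{C'}.
\]
We may take $\nu=1/(k-1)$ with an integer $k$. By Young's inequality, a convolution
of $k$ such densities is bounded by a power of $R$. So $K=kq^2$ will do (the lemma
is empty if $q=0$).
\end{proof}

The last lemma shows that travelling along a straight line in $\fa$ costs no extra
volume. For $V\in\fn$ let $V_\alpha$ be its component in $\fn_\alpha$.

\begin{lem}\label{line}
Fix $a_0\in\fa$. Let $\eta=\exp U_1\cdots\exp U_j$, where $j,L\le R$ and
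$|U_{i,\alpha}|\le Re^{L\theta_i\alpha(a_0)}$ for some
$0\le\theta_1\le\dots\le\theta_j\le1$. Then
\[
 \eta\in B_0(R^C)\cdot\sigma(La_0)\,B_0(R^C)\,\sigma(La_0)^{-1}.
\]
\end{lem}
\begin{proof}
Let $\fn'$ and $\fn''$ be the sums of the $\fn_\alpha$ with $\alpha(a_0)\le0$ and
with $\alpha(a_0)>0$, respectively. They are complementary subalgebras, compatible
with the lower central series. So $\eta=\eta'\eta''$, with factors in $\exp\fn'$
and $\exp\fn''$ which depend polynomially on $\eta$.

A coordinate $f$ of $\log\eta'$ is a polynomial on $N$ annihilated by the
left--invariant fields from $\fn''$. By Taylor's formula, $f(\eta)$ is a sum of at
most $R^C$ terms $(U_{i_1,\alpha_1}\cdots U_{i_r,\alpha_r}f)(e)$, with bounded
coefficients, bounded $r$ and $i_1\le\dots\le i_r$. Suppose that
$(\alpha_l+\dots+\alpha_r)(a_0)>0$ for some $l$. By the
Poincar\'e--Birkhoff--Witt theorem, the product of the last $r-l+1$ fields then
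lies in the left ideal generated by $\fn''$, and the term vanishes. Otherwise
summation by parts gives $\sum_l\theta_{i_l}\alpha_l(a_0)\le0$, and the term is at
most $R^C$. Hence $\eta'\in B_0(R^C)$.

Now apply the same argument to $\sigma(La_0)^{-1}\eta^{-1}\sigma(La_0)$, with
$-a_0$ and $1-\theta_i$ in place of $a_0$ and $\theta_i$, and with $\fn'$ and
$\fn''$ exchanged. This gives the required bound on $\eta''$.
\end{proof}

\medskip
{\bf Asymptotics when $t\to\infty$.}
The main result of this section is the following.

\begin{thm}\label{rank}
For all $x,y\in D$,
\[
 \lim_{t\to\infty}t^{-1/3}\log\big(e^{\lambda_0t}p^D_t(x,y)\big)=-c_*.
\]
\end{thm}
\begin{proof}
Put $L=t^{1/3}$ and fix a small $\delta>0$. The letter $R$ will denote quantities
$e^{C\delta L}$, where $C$ may change but does not depend on $\delta$. We take $t$
large, depending on $\delta$, so that $R$ absorbs constants and powers of $t$.

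At integer times write $Y_i=(g_i,\zeta_i)$, $g_i=\eta_i\sigma(a_i)$ and
$b_i=g_i^{-1}g_{i+1}$. Let $|b|$ be the left--invariant distance from $b$ to $e$.
The manifold $X$ has bounded geometry and $\nabla\log\phi$ is bounded. So, given
the past, $(b_i,\zeta_{i+1})$ has a density at most $Ce^{-c|b_i|^2}$. We may
therefore assume throughout that $|b_i|\le\delta L$ for all $i\le t$. The opposite
event has probability at most $e^{-c\delta^2L^2}$, which is negligible.

We have
\begin{multline*}
 \eta_i^{-1}\eta_{i+1}=\sigma(a_i)\big[b_i\,\sigma(a(b_i))^{-1}\big]\sigma(a_i)^{-1}\\
 \times\big[\sigma(a_i)\sigma(a(b_i))\sigma(a_{i+1})^{-1}\big].
\end{multline*}
The first bracket lies in $B_0(R)$. The second lies in
$\exp[\fc,\fc]\subset\exp\fn_0$ and has size polynomial in $t$. On $\fn_\alpha$ the
maps $\Ad\sigma(a_i)^{\pm1}$ have norms at most $t^Ce^{\pm\alpha(a_i)}$. Hence
$\eta_i^{-1}\eta_{i+1}$ is a product of two elements $\exp U$ with
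$|U_\alpha|\le Re^{\alpha(a_i)}$. By \eqref{prod},
\begin{equation}\label{inbox}
 \alpha(a_l)\le L(m_\alpha+\delta)\text{ for all $\alpha$ and }i\le l<j
 \quad\Longrightarrow\quad\eta_i^{-1}\eta_j\in B_m(R).
\end{equation}

\smallskip
{\it Lower bound.} Fix $m$, a nonempty bounded open convex set $P\subset P(m)$ and
a point $a_*\in P$, all before choosing $\delta$. Put $T_0=\lfloor L^2\rfloor$ and
$T=\lfloor t/2\rfloor-1$. Consider the event that $a(Y_s)$ stays in $\Omega$, and
within $\delta L$ of $(s/T_0)La_*$, for $s\le T_0$, and then stays in $LP$ until
the time $T$. The first part has probability at least $t^{-C}$. This follows from
the limit theorem if $\Omega=\fa$, and in the other case $a(Y_s)$ is a Brownian
motion in a half--space. By \eqref{sd2}, the whole event has probability at least
$R^{-1}e^{-\lambda_1(P)L/2}$.

Since $\alpha(a_*)\le m_\alpha$ for all $\alpha$, Lemma \ref{line} and
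\eqref{inbox} show that on this event $Y_T$ lies in the set
\[
 F=B_0(R)B_m(R)\,\sigma(LP)\times Z.
\]
By Lemma \ref{boxes}, its measure with respect to $\phi^2d\mathrm{vol}$ is at most
$Re^{L\Psi(m)}$. The Cauchy--Schwarz inequality, used as in \cite{Al} and
\cite{CGP}, gives
\[
 \tilde p^D_{2T}(x,x)\ge\int_F\tilde p^D_T(x,\cdot)^2\,\phi^2d\mathrm{vol}
 \ge R^{-1}e^{-L(\lambda_1(P)+\Psi(m))}.
\]
The parabolic Harnack inequality transfers this bound to $\tilde p^D_t(x,y)$. Now
let $\delta\to0$, let $P$ exhaust $P(m)$, and minimize over $m$.

\smallskip
{\it Upper bound.} Let now $T=\lfloor t\rfloor-1$. Use the Gaussian bound for the
last step, from $T$ to $t$. Up to a negligible error, $\tilde p^D_t(x,y)$ is at
most $C$ times the probability of the event
\[
 \mathcal E=\{a_i\in\Omega\text{ and }|b_i|\le\delta L\text{ for all }i<T,\quad
 \eta_T\in B_0(R)\}.
\]

We shall {\it randomize} a bounded number of steps. For every unit vector
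$V\in\fn$,
\[
 e^{-c|b|^2}\le C\int_0^1e^{-c'|\exp(-\tau V)b|^2}d\tau.
\]
So, at the cost of a constant factor, the step $b_i$ may be replaced by
$\exp(\tau V)b_i'$. Here $\tau$ is uniform on $[0,1]$, and $(b_i',\zeta_{i+1})$ is
independent of $\tau$ and of the past. On $\mathcal E$ we have
$|b_i'|\le\delta L+C$. The variable $\tau$ affects neither the points $a_l$ nor the
later steps. Given a letter $X_j\in\fn_\alpha$, we take $V$ proportional to
$\Ad\sigma(a_i)^{-1}X_j$. The effect is to insert into the product for $\eta_T$ a
factor $\exp(\tau'X_j)$, with $\tau'$ uniform on an interval $[0,l]$ and
$t^{-C}\le le^{-\alpha(a_i)}\le t^C$.

Put $A=c_*+1$. Suppose first that $\alpha(a_i)\ge AL$ for some $\alpha$ and some
$i<T$. Randomize the step $i$ with a letter $X_j\in\fn_\alpha$, and fix all
variables except $\tau'$. If two values $\tau',\tau''$ both give
$\eta_T\in B_0(R)$, then a conjugate of $\exp((\tau'-\tau'')X_j)$ lies in $B_0(R)$.
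Conjugation does not change the leading term of $X_j$ in the lower central series,
so $|\tau'-\tau''|\le R$. This part of $\mathcal E$ thus has probability at most
$Re^{-AL}$.

From now on let $\alpha(a_i)<AL$ for all $\alpha$ and all $i<T$. Then every
$\eta_i$ lies in $B_0(e^{CAL})$. Hence there is $A'>0$, independent of $\delta$,
with the following property: inserting boundedly many factors $\exp(\tau'X_j)$ with
$|\tau'|\le e^{-A'L}$ multiplies $\eta_T$ by a bounded element. Such factors can
therefore be inserted at any time without changing the law of the path. We call
them {\it free}.

For an interval $I$ of integers in $[0,T)$ define its {\it type} $m(I)$ as follows.
For $\alpha\ne0$, $m_\alpha(I)$ is the number
\[
 \max\Big(-A',\ \max_{i\in I}\alpha(a_i)/L\Big)
\]
rounded down to a multiple of $\delta$. There are finitely many types. Divide
$[0,T)$ into $K$ nearly equal intervals, with $K$ from Lemma \ref{mix}. Divide each
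of them in the same way, and continue for $h$ generations. Call an interval
{\it uniform} if all its $K$ children have the same type as itself.

Along a branch of this tree the type can only decrease, and it does so a number of
times bounded in terms of $\delta$. If an interval is not uniform, then a randomly
chosen child has a smaller type with probability at least $1/K$. So we can fix
$h=h(\delta)$ such that, for every path, the maximal uniform intervals
$I_1,\dots,I_k$ cover a proportion at least $1-\delta$ of $[0,T)$. There are
boundedly many possibilities for these intervals and their types $m^1,\dots,m^k$,
and we fix one of them. Let $I$ be the interval $I_l$ for which $\Psi(m^l)$ is
largest, and let $m$ be its type.

For $j=1,\dots,K$ let $\alpha$ be the root of the $j$-th letter, the letters being
repeated periodically. If $m_\alpha>-A'$, then the $j$-th child of $I$ contains a
time $i$ with $Lm_\alpha\le\alpha(a_i)<L(m_\alpha+\delta)$. We fix such a time and
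randomize that step. There are at most $T^K$ choices of these times. If
$m_\alpha\le-A'$, we insert a free uniform factor at any time of the $j$-th child.

Now condition on everything except the $K$ uniform variables. By \eqref{inbox}, the
part of the product for $\eta_T$ which corresponds to $I$ has the form considered
in Lemma \ref{mix}. It takes values in $B_m(R)$ and has a density at most
$R/|B_m(1)|$. By Lemma \ref{boxes}, the conditional probability that
$\eta_T\in B_0(R)$ is at most $Re^{-L\Psi(m)}$.

It remains to pay for the path in $\fa$. Write $m^l+\delta$ for the vector $m^l$
with $\delta$ added to the entries with $\alpha\ne0$. For $i\in I_l$ we have
$a_i\in LP(m^l+\delta)$. By the definition of $c_*$ and the choice of $m$,
\[
 \lambda_1(P(m^l+\delta))\ge c_*-\Psi(m^l+\delta)\ge c_*-\Psi(m)-C\delta.
\]
Apply \eqref{sd1} on each $I_l$, starting afresh after every randomized step. The
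probability of the conditions on the path is then at most
$R\exp(-L(1-\delta)(c_*-\Psi(m))_+)$. Multiplying the two bounds and summing over
all choices, we get $P^x(\mathcal E)\le Re^{-c_*L}$. Since $\delta$ is arbitrary,
the theorem follows.
\end{proof}

\begin{rem*}
Let $D=X$. If some $a\in\fa$ has $\alpha(a)<0$ for all nonzero roots, then $P(0)$
is a nonempty cone and $c_*=0$. Otherwise $0$ is a convex combination of nonzero
roots. The inradius of $P(m)$ is then at most $C\Psi(m)$, so
$\lambda_1(P(m))\ge c\Psi(m)^{-2}$ and $c_*>0$. This is the dichotomy of Varopoulos
\cite{V}.
\end{rem*}

{\bf Examples.}
We close with the two main applications. Let $X$ be a symmetric space of noncompact
type, identified with its Iwasawa group $G=N\exp\fa$. Then $\Sigma$ is the set of
positive roots. Every horoball is isometric to a half--space $D=\{\xi>0\}$ with a
unit vector $\xi$ in the closure of the positive Weyl chamber $\fa^+$.

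\begin{cor}\label{symm}
For a horoball $D$ in a symmetric space of noncompact type,
\[
 p^D_t(x,y)=\exp\Big(-|\rho|^2t
 -(3+o(1))\Big(\frac{\kappa^2\lambda_1(T_\xi)}4\,t\Big)^{1/3}+o(t^{1/3})\Big),
\]
where $T_\xi=\{a\in\fa^+:\xi(a)<1\}$ and
\[
 \kappa=\min\Big\{\sum_{\alpha\in\Sigma}(\dim\fn_\alpha)\,\alpha(H)_+:\
 H\in\fa,\ \xi(H)=1\Big\}.
\]
\end{cor}
\begin{proof}
Given $m$, define $H$ by $\alpha(H)=m_\alpha$ for the simple roots $\alpha$. Then
$P(m)\subset\Omega\cap(H-\fa^+)$. This set is empty unless $\xi(H)>0$, and then it
equals $H-\xi(H)T_\xi$. The simple root spaces generate $\fn$, so
$\Psi(m)\ge\sum(\dim\fn_\alpha)\alpha(H)_+$. Equality holds in both relations when
$m_\alpha=\alpha(H)$ for all $\alpha$. Hence
$c_*=\min_{r>0}(\lambda_1(T_\xi)r^{-2}+\kappa r)$.
\end{proof}

In rank one $T_\xi=(0,1)$ and $\kappa=Q$, in agreement with Theorem \ref{main}.

\begin{cor}\label{linear}
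Let $X$ be a connected Lie group with a left--invariant Riemannian metric. Assume
that $X$ has a faithful linear representation, or that it is solvable and simply
connected. Then
\[
 p_t(x,y)=\exp\big(-\lambda_0t-(c_*+o(1))\,t^{1/3}\big).
\]
\end{cor}
\begin{proof}
In the solvable case take $G=X$. A connected linear group is a semidirect product
$B\rtimes H$, where $B$ is simply connected and solvable, and $H$ is linear
reductive with compact centre \cite[Chapter XVIII]{Ho}. Let $S$ be the solvable
Iwasawa subgroup of $H$. Then $G=B\rtimes S$ is simply connected, solvable, closed
and cocompact. Theorem \ref{rank} applies to its action by left translations.
\end{proof}

The brackets do affect the constant. Let $N$ be the Heisenberg group,
$[X_1,X_2]=X_3$, and let $G=N\rtimes\R$, where the unit normal to $\fn$ acts by
$\operatorname{diag}(1,-1,0)$. The nonzero roots are those of $\Sol$. On an
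interval $P(m)\ni0$ of length $r$, however, $\Psi(m)=2r$ instead of $r$. Hence
$c_*=3\pi^{2/3}$, while for $\Sol$ we have $c_*=3(\pi^2/4)^{1/3}$.

\end{document}
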